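\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\be}{\mathbf e}
\newcommand{\fb}{\mathfrak b}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ze}{\zeta}
\newcommand{\vt}{\vartheta}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\loc}{\mathrm{loc}}
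\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Failure of higher integrability]{Stationary biharmonic and harmonic maps into round spheres without higher integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $m\ge5$ we construct a stationary biharmonic map from a Euclidean ball into the round sphere $S^3$ whose gradient lies in no $L^q$ with $q>4$. This answers a question of Guo, Jiang, Xiang and Zheng. The same construction gives, for every $m\ge3$, a stationary harmonic map into the round $S^2$ whose gradient lies in no $L^q$ with $q>2$. We also show that every compact null subset of an $(m-4)$-plane is the singular set of a stationary biharmonic map into some closed manifold, so that the partial regularity theorem for such maps is optimal.
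\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Fix a domain $\Omega\subset\R^m$ and a closed smooth submanifold $N\subset\R^l$, with nearest point projection $\pi_N$. We study the regularity of critical points of the extrinsic bienergy
\[
E(u)=\frac12\int_\Omega|\De u|^2,\qquad u\in H^2(\Omega,N).
\]

\begin{definition}
A map $u\in H^2(\Omega,N)$ is weakly biharmonic if $\frac d{dt}\big|_{t=0}E(\pi_N(u+t\xi))=0$ for all $\xi\in C_c^\infty(\Omega,\R^l)$. It is stationary biharmonic if, in addition, the inner variation
\[
\de E_u(\xi):=\frac d{dt}\Big|_{t=0}E\big(u\circ(\mathrm{id}+t\xi)\big)
\]
vanishes for all $\xi\in C_c^\infty(\Omega,\R^m)$. Weakly and stationary harmonic maps are defined in the same way, with $H^1$ and $|\na u|^2$ in place of $H^2$ and $|\De u|^2$.
\end{definition}

Let $\sing(u)$ be the complement of the largest open set on which $u$ is smooth. The regularity theory of stationary biharmonic maps was started by Chang, Wang and Yang \cite{CWY} for spheres and extended to all targets by C.Y.~Wang \cite{Wang}; see also Struwe \cite{Struwe}. Its main conclusion is
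\begin{equation}\label{eq:partial}
\cH^{m-4}(\sing(u))=0,
\end{equation}
the counterpart of the theorem of Evans \cite{Evans} and Bethuel \cite{Bethuel} on harmonic maps.

Much more is known for minimizers. Scheven \cite{Scheven} proved that $\dim\sing(u)\le m-5$. Using the quantitative stratification of Cheeger and Naber \cite{CN}, Breiner and Lamm \cite{BL} obtained $\na^ju\in L^{q/j}_\loc$ for $q<5$ and $1\le j\le4$. Guo, Jiang, Xiang and Zheng \cite{GJXZ} reached the endpoint by the method of Naber and Valtorta \cite{NV}. Let $r_u(x)$ be the largest $r\le1$ such that $\sum_{j=1}^4r^j|\na^ju|\le1$ on $B_r(x)$. They showed that minimizers satisfy
\begin{equation}\label{eq:GJXZ}
\Vol(\{x\in B_1:r_u(x)<r\})\le Cr^5 .
\end{equation}
In the spirit of Lin's work \cite{Lin} on harmonic maps, \cite{BL,GJXZ} also give higher integrability for stationary maps, provided that the target carries no biharmonic spheres of the relevant dimensions.

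Without such a hypothesis one has $\na u\in L^4_\loc$, but this is true of every bounded $H^2$ map. The following problem is raised in \cite{GJXZ}, where it is pointed out that the harmonic version appears to be open as well.

\medskip
\textbf{Question.} \emph{Let $u$ be a stationary biharmonic map into an arbitrary closed manifold. Is there some $q>4$ for which $\na^ju\in L^{q/j}_\loc$?}
\medskip

Concentrating sequences of smooth solutions rule out a bound in terms of the energy alone, but they say nothing about the integrability of a single map. Algebraic examples do not decide it either. For instance, the stationary harmonic map $(x,z)\mapsto[x:z^j]$ from $\C^2$ to $S^2$ has gradient in $L^q_\loc$ exactly for $q<2+2/j$, so each of these maps has some higher integrability. Our first theorem shows that the answer is negative in all supercritical dimensions, even for a flat domain and a round target.

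\begin{theorem}[Biharmonic maps]\label{thm:bi}
For every $m\ge5$ there is a stationary biharmonic map $u\in H^2(B_2,S^3)$, smooth outside an $(m-5)$-plane, such that
\[
\na^ju\notin L^{q/j}(B_1)\qquad\text{for all }q>4\text{ and all }j\ge1 .
\]
Moreover, there are $A,c>0$ such that $\int_{B_1}|\na u|^4\log^A(2+|\na u|)=\infty$ and
\[
\Vol(\{x\in B_1:r_u(x)<r\})\ge c\,r^4|\log r|^{-A}\qquad\text{for all small }r>0 .
\]
\end{theorem}

Thus \eqref{eq:GJXZ} fails for stationary maps with every exponent larger than $4$. The proof settles the harmonic case at the same time.

\begin{theorem}[Harmonic maps]\label{thm:har}
For every $m\ge3$ there is a stationary harmonic map $u\in H^1(B_2,S^2)$, smooth outside an $(m-3)$-plane, such that $\na^ju\notin L^{q/j}(B_1)$ for all $q>2$ and $j\ge1$. Moreover, $\int_{B_1}|\na u|^2\log^A(2+|\na u|)=\infty$ for some $A>0$.
\end{theorem}

Both theorems pass to spheres of higher dimension by an equatorial inclusion. The Hessian of a stationary harmonic map was recently shown to be locally integrable, see \cite{Li}. By Theorem \ref{thm:har} it need not lie in any $L^p$ with $p>1$, even for a map from $B^3$ to $S^2$ with a single singular point.

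If the target may be chosen, we can also prescribe the singular set and exclude every improvement of $\na u\in L^4$.

\begin{theorem}[Prescribed singular sets]\label{thm:set}
Let $m\ge5$, let $K$ be a nonempty compact subset of the unit ball of $\R^{m-4}$ with Lebesgue measure zero, and let $\Psi\colon[0,\infty)\to[0,\infty)$ be continuous with $\Psi(t)/t^4\to\infty$ as $t\to\infty$. There are a closed smooth submanifold $N\subset\R^{m+7}$ and a stationary biharmonic map $u\in H^2(B_1,N)$ such that
\[
\sing(u)=\{0\}\times K
\]
and $\Psi(|\na u|)$ is not integrable on any open set that meets $\sing(u)$.
\end{theorem}

In particular $\sing(u)$ can have Hausdorff dimension $m-4$, and \eqref{eq:partial} is optimal.

The closest earlier work is that of Jiang, Li and Yu \cite{JLY}, who disproved the codimension three conjecture for stationary harmonic maps. They construct a sphere-valued map with smooth tension field and absorb the error into a smooth metric on $S^2\times\mathbb T^3$. Their result does not cover round or analytic targets. Theorem \ref{thm:set} follows the same two-step plan. Since the bienergy depends on the embedding, we have to build a submanifold instead of a metric.

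In Theorems \ref{thm:bi} and \ref{thm:har} neither the domain nor the target can be adjusted, and the mechanism is different. Energy concentration along an axis at an isolated singularity goes back to Hardt, Lin and Poon \cite{HLP}. We use bubbles of equivariance degree two. If such a bubble of radius $\la(z)$ lies along the $z$-axis, inside a solution that varies on the length scale $\ell(z)$, then to leading order
\[
\la''=c\,\ell^{-2}\la,\qquad c>0 .
\]
We start from a homogeneous solution, for which $\ell=z$, and insert a bubble. Its radius is $\la_1\approx z^\beta$ with $\beta>1$. We then insert a second bubble inside the first. Now $\ell=z^\beta$, so $\log\la_2\approx-cz^{1-\beta}$. This radius vanishes to infinite order, and that destroys all higher integrability.

An analogous exponential law, with time in place of $z$, is known for bubble towers in energy-critical wave equations; see Jendrej \cite{J}, Jendrej and Krieger \cite{JK}, and Krieger and Palacios \cite{KP}. The separation into inner and outer problems is a standard device in gluing constructions, see for example \cite{DPW}.

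Section \ref{sec:bubble} constructs the bubble and proves that it is stable and nondegenerate. Section \ref{sec:linear} contains the linear theory, and Section \ref{sec:glue} shows how to insert one bubble. The theorems are proved in Section \ref{sec:proofs}.

\medskip
\textbf{Notation.} $B_r$ is the ball of radius $r$ about the origin. We write $a\simeq b$ if $a/b$ lies between two positive constants. Higher derivatives of a singular map are taken on its regular set.

\section{Equivariant maps and the bubble}\label{sec:bubble}

\subsection{The reduced equation}
Let $k=1$ in the harmonic case and $k=2$ in the biharmonic case, and put $n=2k$. Points of $\R^{n+1}$ are $X=(x,z)\in\R^n\times\R$, and $r=|x|$. Define $H\colon\R^n\to\R^{k+1}$ by
\[
H(x)=x^2\ \text{ on }\C,\qquad H(x_1,x_2)=(2x_1\bar x_2,|x_1|^2-|x_2|^2)\ \text{ on }\C^2 .
\]
Its components are harmonic quadratic polynomials, and $\om=H/r^2$ has length one. We call a real function $\psi(r,z)$ an \emph{angle}, and set
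\[
u_\psi=(\sin\psi\,\om,\cos\psi)\in S^{k+1},\qquad \be_\psi=(\cos\psi\,\om,-\sin\psi).
\]
The tangential part of $(-\De)^ku_\psi$ is $\cN(\psi)\be_\psi$, where
\begin{equation}\label{eq:N}
\cN(\psi)\,\om=\cos\psi\,(-\De)^k(\sin\psi\,\om)-(\sin\psi\,\om)\,(-\De)^k\cos\psi .
\end{equation}
So the equation to be solved is $\cN(\psi)=0$. The operator $\cN$ is odd, and $\cN(\psi+\pi)=\cN(\psi)$.

\emph{Smoothness and norms of an angle $\psi$ always refer to the vector function $\psi\om$.} Near a point of the axis $\{r=0\}$ we first subtract the multiple of $\pi$ that $\psi$ takes there. We shall use three facts.

\begin{itemize}
\item[(F1)] On a ball, $\cN\colon H^n\to L^2$ is smooth, its derivatives are bounded on bounded sets, and it is weakly sequentially continuous. Indeed, $u_\psi$ is an entire function of $\psi\om$, and in dimension $n+1$ the space $H^n$ is an algebra that embeds compactly into $C^0$.

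\item[(F2)] An $H^n$ solution of $\cN(\psi)=0$ is smooth, with interior bounds depending on its $H^n$ norm. Indeed, $(-\De)^ku=(u\cdot(-\De)^ku)u$, and $|u|=1$ bounds the right side by $C\sum_{0<j<n}|\na^ju||\na^{n-j}u|$. This is subcritical in $H^n$, and the usual bootstrap applies.

\item[(F3)] The sections $\phi\,\be_\psi$ are exactly the tangent fields along $u=u_\psi$ that are equivariant under $O(2)$ if $k=1$, or $U(2)$ if $k=2$. The linearization $\cN'(\psi)$ is the restriction to them of the elliptic Jacobi operator
\[
V\mapsto((-\De)^kV)^\top-(u\cdot(-\De)^ku)V .
\]
Each of $\phi\om$ and $\phi\,\be_\psi$ is a linear function of the other, with coefficients linear in $u$. For smooth $u$, elliptic regularity therefore applies to $\cN'(\psi)$ across the axis.
\end{itemize}

\subsection{Existence and stability of the bubble}
On $\R^n$ we use the variable $y$, and write
\[
\rho=|y|,\qquad t=\log\rho,\qquad R=(1+\rho^2)^{1/2},\qquad\La=y\cdot\na_y,\qquad\langle f,g\rangle=\int_{\R^n}fg\,dy .
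\]
Let $\cS^\nu$ be the class of smooth angles $\phi(\rho)$ with $|\na^j(\phi\om)|\le C_jR^{\nu-j}$ for all $j$.

\begin{lemma}[The bubble]\label{lem:bubble}
There is a smooth solution $Q(\rho)$ of $\cN(Q)=0$ with $Q'<0$ for $\rho>0$ and
\[
Q(1/\rho)=\pi-Q(\rho),\qquad Q(\rho)=\pi-c_0\rho^2+O(\rho^4)\ \text{ as }\rho\to0,\qquad c_0>0 .
\]
Let $L_0$ be the linearization of $\cN$ at $Q$ on $\R^n$, and let $Z=\La Q\in\cS^{-2}$. Then $L_0Z=0$, and
\begin{equation}\label{eq:stable}
\langle L_0\phi,\phi\rangle\ge c\int_\R\Big(\pa_t\phi-\frac{\pa_tZ}Z\phi\Big)^2dt\qquad\text{for all }\phi\in C_c^\infty(0,\infty).
\end{equation}
\end{lemma}

\begin{proof}
The identity $L_0Z=0$ will follow from scaling. For $k=1$ take $Q=2\arctan\rho^{-2}$. Since $\rho^2L_0=-\pa_t^2+\pa_t^2Z/Z$, an integration by parts gives \eqref{eq:stable}.

Let $k=2$. The Laplacian of $S^3$ multiplies $\om$ by $-\mu$, where $\mu=8$. Hence $\rho^4\De^2$ acts on multiples of $\om$ as $\pa_t^4-(4+2\mu)\pa_t^2+\mu^2$, and on radial functions as $\pa_t^4-4\pa_t^2$. So $\vt(t)=\pi-Q(e^t)$ has to be a critical point of
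\[
\int\vt''^2+\vt'^4+(4+2\mu\cos^2\vt)\vt'^2+\mu^2\sin^2\vt\;dt .
\]
For increasing $\vt$ we regard $v=(\vt')^{3/2}$ as a function of $\vt$. This substitution is familiar for fourth order equations \cite{PT,BV}. The integral becomes
\[
\int\tfrac49v'^2+v^2+(4+2\mu\cos^2\vt)v^{2/3}+\mu^2\sin^2\vt\,v^{-2/3}\;d\vt ,
\]
with Euler--Lagrange equation
\begin{equation}\label{eq:v}
-\tfrac43v''+W=0,\qquad W=3v+(4+2\mu\cos^2\vt)v^{-1/3}-\mu^2\sin^2\vt\,v^{-5/3}.
\end{equation}
For $v=(a\sin\vt)^{3/2}$ the left side of \eqref{eq:v} has the sign of
\[
a^4(5\sin^2\vt-\cos^2\vt)+a^2(4+16\cos^2\vt)-64 .
\]
This is negative for $a=1$ and equals $32\sin^2\vt$ for $a=2$. So we have an ordered pair of sub- and supersolutions. Between them,
\begin{equation}\label{eq:convex}
\pa_vW=3-\tfrac13(4+2\mu\cos^2\vt)v^{-4/3}+\tfrac53\mu^2\sin^2\vt\,v^{-8/3}\ge20\,v^{-4/3}.
\end{equation}
Solve \eqref{eq:v} between them on $[\ep,\pi-\ep]$, with the boundary values of the supersolution. The solution is unique by \eqref{eq:convex}, hence symmetric about $\pi/2$. Letting $\ep\to0$ gives a symmetric solution on $(0,\pi)$ with $\sin\vt\le v^{2/3}\le2\sin\vt$.

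Define $\vt(t)$ by $\vt'=v(\vt)^{2/3}$ and $\vt(0)=\pi/2$. Then $\vt(-t)=\pi-\vt(t)$. A compactly supported variation $\phi$ of $\vt$ induces a compactly supported variation of $v$, with first order term
\[
\dot v=\tfrac32(\vt')^{1/2}\big(\phi'-\phi\,\vt''/\vt'\big).
\]
Thus $\vt$ is a critical point, and half of its second variation equals
\[
\int\tfrac49\dot v'^2+\tfrac13\pa_vW\,\dot v^2\,d\vt\ge15\int\big(\phi'-\phi\,\vt''/\vt'\big)^2dt .
\]
This is \eqref{eq:stable}.

For $t\le0$ we have $ce^{2t}\le\vt\le Ce^t$. Near $\vt=0$, equation \eqref{eq:v} gives $v''=O(\vt^{-1/2})$. By interpolation $v'=O(\vt^{1/2})$, so $\vt'$ and $\vt''$ are $O(\vt)$. The fourth order equation then reads $(4-\pa_t^2)(16-\pa_t^2)\vt=O(e^{3t})$. Hence $\vt=c_0e^{2t}+O(e^{3t})$, together with four derivatives, and the lower bound gives $c_0>0$. In particular $Q$ is of class $H^4$ near the origin, and so it is smooth by (F2). A smooth angle is even in $\rho$, which gives the stated expansion.
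\end{proof}

From now on $\be=\be_Q$, and $Y\in C_c^\infty(0,\infty)$ is a fixed function of $\rho$ with $\langle Y,Z\rangle=1$.

\begin{lemma}\label{lem:L0}
{\upshape(i)} There is $c>0$ such that, whenever the right side is finite,
\[
\langle L_0\phi,\phi\rangle+\langle\phi,Y\rangle^2\ge c\int_{\R^n}R^{-n}\phi^2+|\na^k(\phi\om)|^2 .
\]

{\upshape(ii)} If $f\in\cS^{-n}$ and $\langle f,Z\rangle=0$, then $f=L_0\varphi$ for some $\varphi\in\cS^0$.

{\upshape(iii)} $L_0\rho^2\in\cS^{-n}$ and $J:=\langle L_0\rho^2,Z\rangle>0$.
\end{lemma}

\begin{proof}
As $|t|\to\infty$, the coefficients of $\rho^nL_0$ converge exponentially, with all derivatives, to those of $4-\pa_t^2$ if $k=1$, and of $(4-\pa_t^2)(16-\pa_t^2)$ if $k=2$. The leading coefficient is constant.

(i) A point has zero $H^k$ capacity in $\R^n$, so we may assume $\phi\in C_c^\infty(0,\infty)$. The right side is then comparable to $\|\phi\|^2_{H^k(dt)}$. On $H^k(dt)$ the left side is a compact perturbation of a coercive form. By \eqref{eq:stable} it is positive for $\phi\ne0$. Hence it is coercive.

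(ii) The limiting operator has no imaginary characteristic root. So for large $t$ there is a solution that is bounded with all its derivatives. After subtracting a cutoff of it, we may assume that $f$ has compact support; it is still orthogonal to $Z$. By (i) we can solve $L_0\varphi+\langle\varphi,Y\rangle Y=f$ in $H^k(dt)$. Pairing with $Z$ gives $\langle\varphi,Y\rangle=0$, and $\varphi\in\cS^0$ by elliptic regularity.

(iii) The first claim holds because $\rho^2\om=H$ is harmonic and $Q=O(\rho^{-2})$. Since $L_0Z=0$, Green's formula expresses $J$ as a boundary term at infinity, where $Z\sim-2c_0\rho^{-2}$. For $k=1$ we get
\[
J=-2c_0|S^1|\,\rho\big(\rho^2(\rho^{-2})'-\rho^{-2}(\rho^2)'\big)=8c_0|S^1|.
\]
For $k=2$ we have $\De(\rho^{-2}\om)=-8\rho^{-4}\om$, and so
\[
J=16c_0|S^3|\,\rho^3\big(\rho^{-4}(\rho^2)'-\rho^2(\rho^{-4})'\big)=96c_0|S^3|.\qedhere
\]
\end{proof}

\subsection{The homogeneous solution}
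On $0$-homogeneous functions on $\R^{n+1}$, the operator $|X|^n(-\De)^k$ is $-\De_{S^2}$ if $k=1$, and the Paneitz operator $\De_{S^4}^2-2\De_{S^4}$ if $k=2$; compare \cite{Scheven}. Stereographic projection turns these into positive multiples of $(-\De_{\R^n})^k$. Hence
\[
U_*(r,z)=Q\Big(\frac r{|X|+z}\Big)-\pi
\]
is a smooth solution of $\cN(U_*)=0$ on $\R^{n+1}\setminus\{0\}$. It satisfies
\begin{equation}\label{eq:Ustar}
U_*(r,-z)=-\pi-U_*(r,z),\qquad U_*=-\frac{c_0r^2}{4z^2}+O\Big(\frac{r^4}{z^4}\Big)\quad\text{for }z>0 .
\end{equation}

\section{Linear theory}\label{sec:linear}

\subsection{The straight bubble}
Regard $Q$ as a function of $(y,\ze)\in\R^n\times\R$. The linearization of $\cN$ at $Q$ is
\[
L=L_0-L_1\pa_\ze^2+(k-1)\pa_\ze^4,\qquad L_1\phi=k\,\be\cdot(-\De_y)^{k-1}(\phi\,\be).
\]
The operator $L_1$ is symmetric and positive, and $L_1Z\in\cS^{-n}$. Put
\[
I=\langle L_1Z,Z\rangle>0,\qquad\cL=R^nL,\qquad(\Pi F)(\ze)=\langle R^{-n}F(\cdot,\ze),Z\rangle .
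\]

The \emph{cell} centered at $(y,\ze)$ is the ball of radius $R/4$ about this point. We denote by $[\phi]_j(y,\ze)$ the $H^j$ norm of the angle $\phi$ on this cell, after the cell has been dilated to unit size. For a function $g$ of $\ze$ alone, put $[g]^2=R^{-1}\int_{\ze-2R}^{\ze+2R}g^2$. Let $\cH^j_\gamma$ be the space of angles with finite norm
\[
\|\phi\|_{j,\gamma}^2=\sum_{i\le j}\int R^{2i-2\gamma-n}|\na^i(\phi\om)|^2\,dy\,d\ze\simeq\int[\phi]_j^2\,R^{-2\gamma-n}\,dy\,d\ze .
\]

We shall modulate the radius of the bubble by a function $a(\ze)$. To avoid a loss of derivatives, we smooth $a$ at the scale $R$. Fix an even $\eta\in C_c^\infty(-1,1)$ with integral one, and set
\[
\tilde a(y,\ze)=\int a(\ze+Rs)\eta(s)\,ds .
\]
Affine functions are unchanged by this operation. Let $a^\flat$ be the affine Taylor polynomial of $a$ at the center of a cell. Putting the derivatives on $\eta$, we find on the dilated cell
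\begin{equation}\label{eq:flat}
\|\tilde a-a^\flat\|_{C^n}\le CR^2[a''].
\end{equation}
Since $L(aZ)=0$ for affine $a$, the formula $Ta''=\cL(\tilde aZ)$ defines a linear operator $T$. By \eqref{eq:flat} and $Z\in\cS^{-2}$,
\begin{equation}\label{eq:T}
[Tg]_0\le C[g].
\end{equation}
Thus $T\colon L^2(\R)\to\cH^0_\gamma$ is bounded for every $\gamma>0$.

\begin{proposition}\label{prop:model}
There are $\gamma\in(0,\frac12)$ and a bounded linear map $F\mapsto(\phi,g,w)$ from $\cH^0_\gamma$ to $\cH^n_\gamma\times L^2(\R)\times L^2(\R)$ such that
\[
\cL\phi+Tg=F,\qquad Ig=-\Pi F+w' .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1. (A coercive operator)} Let $\widetilde\cL\phi=\cL\phi+\langle\phi,Y\rangle R^nY$. By Lemma \ref{lem:L0}(i), the quadratic form of $R^{-n}\widetilde\cL$ controls
\[
\int R^{-n}\phi^2+|\na_y^k(\phi\om)|^2+|\pa_\ze^k\phi|^2\;dy\,d\ze .
\]
By Plancherel's theorem and interpolation on cells, this is comparable to $\|\phi\|_{k,0}^2$. The Lax--Milgram lemma and interior elliptic estimates on cells show that $\widetilde\cL\colon\cH^n_0\to\cH^0_0$ is an isomorphism. Conjugation by $R^\gamma$ changes this operator by $O(\gamma)$ in norm. We fix $\gamma\in(0,\frac12)$ so small that $\widetilde\cL\colon\cH^n_\gamma\to\cH^0_\gamma$ is an isomorphism.

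Let $\xi$ be the Fourier variable dual to $\ze$. If $\phi$ has spectrum in $\{|\xi|\ge\xi_0\}$, then $\int|\pa_\ze^k\phi|^2$ controls $\int\langle\phi,Y\rangle^2d\ze$. So for each $\xi_0>0$ the operator $\cL$ itself is an isomorphism between the subspaces of $\cH^n_0$ and $\cH^0_0$ with this spectrum.

\textbf{Step 2. (Low frequencies)} Call an operator \emph{exact} if it equals $\pa_\ze$ composed with a bounded operator into $L^2(\R)$. Since $L_0Z=0$,
\[
\Pi\cL\phi=\pa_\ze\big(-\langle\pa_\ze\phi,L_1Z\rangle+(k-1)\langle\pa_\ze^3\phi,Z\rangle\big).
\]
By the Cauchy--Schwarz inequality and $\gamma<1$, the operator $\Pi\cL$ is exact on $\cH^n_\gamma$. Define $PF=\langle\widetilde\cL^{-1}F,Y\rangle$. Applying $\Pi$ to the equation $\widetilde\cL\phi=F$ shows that $\Pi-P$ is exact on $\cH^0_\gamma$. In the same way,
\[
\Pi Tg=-\langle\tilde gZ,L_1Z\rangle+(k-1)\pa_\ze\langle Z\pa_\ze\tilde g,Z\rangle .
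\]
For fixed $y$, the function $\tilde g-g$ has a primitive of $L^2$ norm at most $CR\|g\|_{L^2}$, and $\|\pa_\ze\tilde g\|_{L^2}\le CR^{-1}\|g\|_{L^2}$. Since $ZL_1Z=O(R^{-n-2})$, the operator $g\mapsto\Pi Tg+Ig$ is exact. Hence so is $g\mapsto PTg+Ig$. Now $PT$ commutes with translations, so it is a Fourier multiplier $\mathfrak m(\xi)$, and $|\mathfrak m(\xi)+I|\le C|\xi|$.

\textbf{Step 3. (The solution)} Fix $\xi_0>0$ such that $|\mathfrak m|\ge I/2$ on $[-\xi_0,\xi_0]$, and define
\[
\hat g=\mathfrak m^{-1}1_{\{|\xi|\le\xi_0\}}\widehat{PF}.
\]
By Step 2 the map $F\mapsto Ig+\Pi F$ is exact, which defines $w$. The function $P(F-Tg)$ has spectrum in $\{|\xi|\ge\xi_0\}$. By Step 1 we can solve $\cL\phi_0=P(F-Tg)R^nY$ with $\phi_0\in\cH^n_0\subset\cH^n_\gamma$. Then $\phi=\widetilde\cL^{-1}(F-Tg)+\phi_0$ satisfies $\cL\phi=F-Tg$.
\end{proof}

\subsection{A thin cone}
Let $V_0,V_1$ be bounded functions of $\rho$. Choose $\sigma\in(0,\gamma)$ such that $-\sigma$ is not the real part of a root of
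\begin{equation}\label{eq:indicial}
-Is(s-1)+(\Pi V_1)s+\Pi V_0=0,
\end{equation}
and put $\tau=\frac32+\sigma$. For $0<\kappa<\frac1{10}$ and $\ze_0\ge10/\kappa$, let
\[
\Gamma=\{(y,\ze):\ze>\ze_0,\ R<\kappa\ze\},\qquad\de=R/\ze .
\]
Let $\cY$ be the space of angles on $\Gamma$ with norm $\|F\|_\cY=\|1_\Gamma\ze^\tau F\|_{0,\gamma}$. A bound $[F]_0\le F_0$ at all points of $\Gamma$ implies $\|F\|_\cY\le C\|F_0\|_\cY$. Let $\cX$ be the space of pairs $(a(\ze),\phi(\rho,\ze))$ on $\{\ze>\ze_0/2\}$, with the norm
\[
\|(a,\phi)\|_\cX=\sum_{j=0}^2\|\ze^{\tau-2+j}a^{(j)}\|_{L^2}+\|\ze^\tau\phi\|_{n,\gamma}
\]
taken over that set. The local size of a pair is the function
\[
M(a,\phi)=\ze^{-2}|a|+\ze^{-1}|a'|+[a'']+[\phi]_n\quad\text{on }\Gamma .
\]
If $\|(a,\phi)\|_\cX\le1$, then Fubini's theorem and the one-dimensional Sobolev inequality give
\begin{equation}\label{eq:X}
\|M(a,\phi)\|_\cY\le C,\qquad|a|+\ze|a'|+R^2[a'']\le C\ze^{-\sigma},\qquad[\phi]_n\le C\ze^{-\tau}
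\end{equation}
on $\Gamma$. Here we used $\int R^{-2\gamma-n}dy<\infty$, $R\le\ze$ and $\gamma<\frac12$. The constants do not depend on $\kappa$ or $\ze_0$.

\begin{proposition}\label{prop:cone}
If $\kappa$ is small, then the operator $\cA\colon\cX\to\cY$,
\[
\cA(a,\phi)=\cL(\phi+\tilde aZ)+\ze^{-1}a'V_1+\ze^{-2}aV_0,
\]
has a right inverse of norm at most $C_1$, where $C_1$ does not depend on $\kappa$ or $\ze_0$.
\end{proposition}

\begin{proof}
Let $\|F\|_\cY=1$, and extend $F$ by zero. The Euler equation
\[
-Ia_*''+\ze^{-1}(\Pi V_1)a_*'+\ze^{-2}(\Pi V_0)a_*=\Pi F\quad\text{on }(0,\infty)
\]
has indicial equation \eqref{eq:indicial}. By the choice of $\sigma$, the Fourier transform in $\log\ze$ gives a solution with $\|\ze^{\tau-2+j}a_*^{(j)}\|_{L^2}\le C$ for $j\le2$. Put
\[
F_*=1_{\{\ze>\ze_0/2\}}\big(F-\ze^{-1}a_*'V_1-\ze^{-2}a_*V_0\big).
\]
Then $\|\ze^\tau F_*\|_{0,\gamma}\le C$, and $\Pi F_*=-Ia_*''$ for $\ze>\ze_0/2$.

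Apply Proposition \ref{prop:model} to $\ze^\tau F_*$, obtaining $(\phi_*,g,w)$. On $\{\ze>\ze_0/2\}$ set $\phi=\ze^{-\tau}\phi_*$, and solve $a''=\ze^{-\tau}g$ with $a,a'\to0$ at infinity. Since $\tau>\frac32$, Hardy's inequality gives $\|(a,\phi)\|_\cX\le C$. Moreover $I(a-a_*)''=\ze^{-\tau}w'$. An integration by parts and Hardy's inequality give
\[
\|\ze^\tau(a-a_*)'\|_{L^2}+\|\ze^{\tau-1}(a-a_*)\|_{L^2}\le C .
\]
Thus $\ze^{-1}(a-a_*)'V_1+\ze^{-2}(a-a_*)V_0$ has norm at most $C/\ze_0$ in $\cY$.

On a dilated cell, $\ze^\tau$ is constant up to a relative error $O(\de)$ in $C^n$. Together with \eqref{eq:T} and $\cL\phi_*+Tg=\ze^\tau F_*$, this yields
\[
[\cL(\phi+\tilde aZ)-F_*]_0\le C\de\,M(a,\phi)\quad\text{on }\Gamma .
\]
Therefore $\|\cA(a,\phi)-F\|_\cY\le C(\kappa+\ze_0^{-1})\le C\kappa$. The construction is linear in $F$, so a Neumann series completes the proof.
\end{proof}

\section{Gluing lemma}\label{sec:glue}

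We now insert a thin bubble into a given background $U$, which need not be a solution. For $\alpha\ge1$ write
\[
\ell(z)=z^\alpha,\qquad\mathcal C(s,z_1)=\{r<s\ell(z),\ 0<z<z_1\}.
\]

\begin{definition}[Admissible data]\label{def:adm}
Let $\nu>\ell'(0)$, and let $U_\infty$ be a smooth angle on $\overline{B_{1/2}}$ that vanishes on the axis. Let $U\in H^n_\loc$ and $f\in L^2_\loc$ be angles on the union of the balls $B_{\ell(z)/2}((0,z))$, $0<z\le z_*$, and let $\la>0$ be smooth on $(0,z_*]$. The triple $(U,\la,f)$ is admissible of type $(\alpha,\nu,U_\infty)$ if the following hold.
\begin{itemize}
\item[(A1)] As $z\to0$, $U((0,z)+\ell(z)\,\cdot\,)\to U_\infty$ in $H^n(B_{1/2})$, and in $C^\infty$ on some smaller ball about $0$. We write $U=b(z)r^2+O(r^4)$ near the axis.
\item[(A2)] $I\la''+Jb\la=0$, and $\ell\la'/\la\to\nu$ as $z\to0$.
\item[(A3)] $\int\la^{-5}f^2\,dX<\infty$.
\end{itemize}
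An admissible family consists of triples of one type, parametrized by a compact metric space, for which {\upshape(A1)--(A3)} hold uniformly. We also require that $U$, $\la$, $f$ depend continuously on the parameter: weakly in $H^n_\loc$, in $C^\infty_\loc$, and weakly in $L^2_\loc$, respectively.
\end{definition}

Put $d=(r^2+\la(z)^2)^{1/2}$. Let $[\![\,\cdot\,]\!](X)$ denote the $H^n$ norm on $B_{d/8}(X)$, after this ball has been dilated to unit size.

\begin{lemma}[Gluing lemma]\label{lem:glue}
There is $s\in(0,\frac14)$, depending only on the type, with the following property. For every admissible family there are $z_1>0$ and angles $h\in H^n_\loc(\mathcal C(2s,2z_1))$, equal to $\pi$ on the axis and weakly continuous in the parameter, such that
\begin{equation}\label{eq:glue}
\cN(U+h)=\cN(U)+f .
\end{equation}
On $\mathcal C(s,z_1)$ we have, uniformly in the parameter,
\begin{equation}\label{eq:hbound}
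[\![h-Q(r/\la)]\!]=o(1)\,\frac\la d\ \text{ as }z\to0,\qquad[\![h]\!]\le C\,\frac\la d .
\end{equation}
\end{lemma}

\begin{proof}
In Steps 1--3 the constants $C$ depend only on the type. We choose $\kappa$ small depending on the type, and afterwards $\ze_0$ large depending on $\kappa$ and the family. In these steps $o(1)$ refers to $\ze_0\to\infty$. A bar denotes the value at the center of a cell, and all cells have their centers in $\Gamma$.

\textbf{Step 1. (Coordinates)} Put
\[
y=\frac x{\la(z)},\qquad\ze=\int_z^{z_*}\frac{dz'}{\la(z')},\qquad p=\la'(z),\qquad\fb=\la^2b,\qquad\nu_0=\nu-\ell'(0)>0 .
\]
Since $\int_0dz/\ell=\infty$, (A2) gives $\ell/\la\to\infty$ as $z\to0$. Also
\[
\frac d{d\ze}\,\frac\ell\la=\frac{\ell\la'}\la-\ell'\to\nu_0 .
\]
Hence $\ze\to\infty$ and $\ell/\la\sim\nu_0\ze$. It follows that $\ze p$ and $\ze^2\fb$ have limits $p_\infty$ and $\fb_\infty$, which depend only on the type. By (A2),
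\begin{equation}\label{eq:pz}
\pa_\ze p=-\la\la''=J\fb/I .
\end{equation}
By (A1), each $\ell^{2+j}b^{(j)}$ has a limit determined by $U_\infty$. Using $\pa_\ze=-\la\,d/dz$ and induction, we find for large $\ze$ and $j\le n$ that
\[
|\pa_\ze^jp|\le C\ze^{-1-j},\qquad|\pa_\ze^j\fb|\le C\ze^{-2-j}.
\]
In particular, on a dilated cell the map $(y,\ze)\mapsto X$ is a similarity up to a relative error $O(\de)$ in $C^n$.

We claim that
\begin{equation}\label{eq:U}
[U-\bar\fb\rho^2]_n\le C\de^3,\qquad[U]_n\le C\de^2 .
\end{equation}
In the variable $(X-(0,\bar z))/\ell(\bar z)$, the cell has diameter $\simeq\de$ and lies in $B_{C\de}\subset B_{1/2}$. If $B_{C\de}$ lies in the ball of smooth convergence in (A1), then \eqref{eq:U} is Taylor's formula at the origin, where the $2$-jet of $U\om$ is $\bar\ell^2\bar bH$. Otherwise $\de$ is bounded below. We then apply Taylor's formula to $U_\infty$, and the remaining error is $o(1)\le\de^3$ by (A1).

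Put $D=\pa_\ze+p\La$. Then $\la\pa_z=-D$, and
\begin{equation}\label{eq:D}
\la^2\De_x=\De_y,\qquad\la^2\pa_z^2=(D+p)D,\qquad\la^4\pa_z^4=(D+3p)(D+2p)(D+p)D .
\end{equation}
Let $\cM=R^n\la^n\cN$, written in the variables $(y,\ze)$. Let $\cM_0$ be $R^n$ times the operator \eqref{eq:N} formed with $\De_y+\pa_\ze^2$, so that $\cM_0'(Q)=\cL$. By (F1) and \eqref{eq:D}, on each dilated cell $\cM$ and $\cM_0$ are smooth maps $H^n\to L^2$ with uniformly bounded derivatives on bounded sets. On such sets
\begin{equation}\label{eq:MM0}
\|\cM-\cM_0\|_{C^2}\le C\de .
\end{equation}

\textbf{Step 2. (Affine modulations)} By Lemma \ref{lem:L0}(ii) there are $\varphi_1,\varphi_2\in\cS^0$ with
\begin{equation}\label{eq:varphi}
L_0\varphi_1=k\,\be\cdot(-\De_y)^{k-1}(\La+1)\La u_Q,\qquad L_0\varphi_2=\frac JIL_1Z-L_0\rho^2 .
\end{equation}
Indeed, both right sides lie in $\cS^{-n}$. The second is orthogonal to $Z$ by the definitions of $I$ and $J$. So is the first, because $Z\be=\La u_Q$ and $\La+1$ is skew-symmetric for the form $\int w\cdot(-\De)^{k-1}w$ on $\R^{2k}$. Put
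\[
\phi_1=p^2\varphi_1+\fb\varphi_2,\qquad Q_a=Q(e^a\rho),\qquad Z_a=Z(e^a\rho).
\]
For a real number $a_0$, let $L_0^{a_0}$ be the linearization of $\cN$ at $Q_{a_0}$ on $\R^n$. Define a function of $\rho$ by
\begin{align*}
\Phi(a_0,a_1,p,\fb)={}&-kR^n\,\be_{Q_{a_0}}\cdot(-\De_y)^{k-1}\Big[(p+a_1)^2\La^2+\Big(\frac{J\fb}I+p^2+pa_1\Big)\La\Big]u_{Q_{a_0}}\\
&+R^nL_0^{a_0}(\fb\rho^2)+R^nL_0^{a_0}(p^2\varphi_1+\fb\varphi_2).
\end{align*}
It is a smooth function of its four parameters with values in $L^\infty(\R^n)$. By \eqref{eq:varphi} and homogeneity,
\begin{equation}\label{eq:Phi}
\Phi(0,0,p,\fb)=0,\qquad\Phi(a_0,a_1,p,\fb)=\ze^{-2}\Phi(a_0,\ze a_1,\ze p,\ze^2\fb).
\end{equation}

Fix a cell and an affine function $a(\ze)$ with $|\bar a|+\bar\ze|a'|\le1$. We claim that
\begin{equation}\label{eq:affine}
\big[\cM(U+Q_a+\phi_1)-\cM(U)-\Phi(\bar a,a',\bar p,\bar\fb)\big]_0\le C\de\ze^{-2},
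\end{equation}
and that the first derivatives of the expression in brackets with respect to $(\bar a,\bar\ze a')$ obey the same bound. If $\bar\rho\le1$, we first subtract $\pi$ from $Q_a$. Then
\begin{equation}\label{eq:Qa}
[Q_a]_n\le CR^{-2},\qquad[Q_a-Q_{\bar a}]_n\le CR^{-2}\de .
\end{equation}
We split $\cM(U+Q_a+\phi_1)-\cM(U)$ into three terms.

The first is $\cM(Q_a)$. The part without $z$-derivatives vanishes, because $Q_a$ is a solution on $\R^n$ for each $\ze$. We have $Du_{Q_a}=(p+a')\La u_{Q_a}$. By \eqref{eq:pz} and \eqref{eq:D}, the part with two $z$-derivatives is exactly the first line of $\Phi(a,a',p,\fb)$. Freezing the parameters costs $O(\de\ze^{-2})$. If $k=2$ there is also a part with four $z$-derivatives, of size $R^4\ze^{-4}R^{-2}=\de^2\ze^{-2}$.

The second term is
\[
\cM(U+Q_a)-\cM(U)-\cM(Q_a)=\int_0^1\!\!\int_0^1\cM''(t_1Q_a+t_2U)(Q_a,U)\,dt_1dt_2 .
\]
It has size $R^{-2}\de^2=\ze^{-2}$. In the integral, replace $\cM$ by $\cM_0$, $Q_a$ by $Q_{\bar a}$, $t_2U$ by $0$, and the remaining $U$ by $\bar\fb\rho^2$. By \eqref{eq:U}, \eqref{eq:MM0} and \eqref{eq:Qa}, each replacement costs $O(\de\ze^{-2})$. What remains is
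\[
\big(\cM_0'(Q_{\bar a})-\cM_0'(0)\big)(\bar\fb\rho^2)=R^nL_0^{\bar a}(\bar\fb\rho^2),
\]
because $H$ is harmonic.

The third term is $\cM(U+Q_a+\phi_1)-\cM(U+Q_a)$. We have $[\phi_1]_n\le C\ze^{-2}$, and freezing $p,\fb$ changes $\phi_1$ by $O(\de\ze^{-2})$. So this term equals $R^nL_0^{\bar a}(\bar p^2\varphi_1+\bar\fb\varphi_2)+O(\de\ze^{-2})$.

This proves \eqref{eq:affine}. The derivatives of $Q_a$ and $Q_a-Q_{\bar a}$ with respect to $(\bar a,\bar\ze a')$ also satisfy \eqref{eq:Qa}. Differentiating the same three formulas therefore gives the bound for the derivatives.

\textbf{Step 3. (General modulations)} Let $V_0$ and $V_1$ be the derivatives of $\Phi$ with respect to $a_0$ and $a_1$ at $(0,0,p_\infty,\fb_\infty)$. They depend only on the type. We use them to define $\sigma,\cX,\cY$ and $\cA$ as in Section \ref{sec:linear}. For $(a,\phi)$ in the unit ball of $\cX$, put
\begin{equation}\label{eq:h}
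h=Q_{\tilde a}+\phi_1+\phi,\qquad\cF(a,\phi)=\cM(U+h)-\cM(U).
\end{equation}
By \eqref{eq:Phi} and \eqref{eq:affine}, $[\cF(0,0)]_0\le CR\ze^{-3}$. Since $\sigma<\gamma$,
\begin{equation}\label{eq:F0}
\|\cF(0,0)\|_\cY^2\le C\int_{\ze_0}^\infty\ze^{2\tau-6}\ze^{2-2\gamma}\,d\ze\le C\ze_0^{2\sigma-2\gamma}=o(1).
\end{equation}
We claim that on the unit ball of $\cX$,
\begin{equation}\label{eq:Lip}
\operatorname{Lip}(\cF-\cA)\le C\kappa+o(1).
\end{equation}

Fix a cell. Let $\psi=U+h$ and $\psi^\flat=U+Q_{a^\flat}+\phi_1$. By \eqref{eq:flat}, \eqref{eq:X} and \eqref{eq:U},
\begin{equation}\label{eq:psi}
[\psi-Q]_n\le C(\de+\ze^{-\sigma}),\qquad[\psi-\psi^\flat]_n+[Z_{\tilde a}-Z_{a^\flat}]_n\le CM(a,\phi).
\end{equation}
The derivative of $\cF$ in a direction $(a_*,\phi_*)\in\cX$ is $\cM'(\psi)(\tilde a_*Z_{\tilde a}+\phi_*)=T_1+T_2+T_3$, where
\begin{align*}
T_1&=\cM'(\psi)\big((\tilde a_*-a_*^\flat)Z_{\tilde a}+\phi_*\big),\\
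T_2&=\cM'(\psi^\flat)(a_*^\flat Z_{a^\flat}),\\
T_3&=\cM'(\psi)(a_*^\flat Z_{\tilde a})-\cM'(\psi^\flat)(a_*^\flat Z_{a^\flat}).
\end{align*}
For $T_1$ we use \eqref{eq:flat}, \eqref{eq:MM0}, the first bound in \eqref{eq:psi}, the bound $[Z_{\tilde a}-Z]_n\le CR^{-2}\ze^{-\sigma}$, and $\cL(a_*^\flat Z)=0$. They give
\[
[T_1-\cL(\phi_*+\tilde a_*Z)]_0\le C(\de+\ze^{-\sigma})M(a_*,\phi_*).
\]
The term $T_2$ is a derivative within the affine family of Step 2. The parameters $(\bar a,\bar\ze a'(\bar\ze),\bar\ze\bar p,\bar\ze^2\bar\fb)$ are within $o(1)$ of $(0,0,p_\infty,\fb_\infty)$. Hence \eqref{eq:Phi} and the derivative form of \eqref{eq:affine} give
\[
[T_2-\ze^{-1}a_*'V_1-\ze^{-2}a_*V_0]_0\le(C\de+o(1))M(a_*,\phi_*).
\]
Here we also used that $\ze^{-1}a_*'$ and $\ze^{-2}a_*$ oscillate by at most $C\de M(a_*,\phi_*)$ on the cell. Finally, the second bound in \eqref{eq:psi} and \eqref{eq:X} give
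\[
[T_3]_0\le CM(a,\phi)\big(|a_*|+\ze|a_*'|\big)\le C\ze_0^{-\sigma}M(a,\phi)\,\|(a_*,\phi_*)\|_\cX .
\]
Take the $\cY$ norms of these three bounds, use \eqref{eq:X}, and integrate along segments. This proves \eqref{eq:Lip}.

\textbf{Step 4. (Conclusion)} We have $dy\,d\ze=\la^{-n-1}dX$, and $R\la\le\ze\la\le1$ on $\Gamma$ if $\ze_0$ is large. Since $\tau<2$, (A3) gives
\begin{equation}\label{eq:fsmall}
\|R^n\la^nf\|_\cY^2\le\ze_0^{2\tau-4}\int\la^{-5}f^2\,dX\to0\quad\text{as }\ze_0\to\infty .
\end{equation}
Let $\mathcal P$ be the right inverse from Proposition \ref{prop:cone}. By \eqref{eq:F0}, \eqref{eq:Lip} and \eqref{eq:fsmall}, we can fix first $\kappa$ and then $\ze_0$ so that
\[
F\mapsto R^n\la^nf-(\cF-\cA)(\mathcal PF)
\]
is a contraction of the ball $\{\|F\|_\cY\le1/C_1\}$. Let $F$ be its fixed point and $(a,\phi)=\mathcal PF$. Then the angle $h$ in \eqref{eq:h} solves \eqref{eq:glue} on $\Gamma$. Put $s=\kappa/(4\nu_0)$. Since $\ell/\la\sim\nu_0\ze$, we have $\mathcal C(2s,2z_1)\subset\Gamma$ for small $z_1$. By \eqref{eq:X},
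\[
[h-Q]_n\le C(R^{-2}\ze^{-\sigma}+\ze^{-\tau})\le CR^{-1}\ze^{-\sigma}.
\]
As $R=d/\la$ and $[Q]_n\le CR^{-2}$, this gives \eqref{eq:hbound}.

The set $\Gamma$ and the operator $\mathcal P$ are the same for the whole family. Along a convergent sequence of parameters, the changes of coordinates and the functions $\phi_1$ converge in $C^\infty_\loc$. By (F1), every weak limit of the fixed points $F$ is a fixed point for the limiting parameter. That fixed point is unique, so $h$ is weakly continuous in the parameter.
\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:bi} and Theorem \ref{thm:har}}

We apply Lemma \ref{lem:glue} twice. The errors made in cutting off the two bubbles are removed by a fixed point argument.

\begin{proof}[Proof of Theorems \ref{thm:bi} and \ref{thm:har}]
Define $\beta>1$ and $\nu_2>0$ by
\[
\beta(\beta-1)=\frac{Jc_0}{4I},\qquad\nu_2^2=\frac{Jc_0}I .
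\]
(For $k=1$ one has $c_0=2$, $I=4\pi^2$, $J=32\pi$, so $\beta(\beta-1)=4/\pi$.) Let $s_1$ and $s_2$ be given by Lemma \ref{lem:glue} for the types
\[
\big(1,\ \beta,\ U_*((0,1)+\cdot\,)\big)\qquad\text{and}\qquad\big(\beta,\ \nu_2,\ Q(r)-\pi\big).
\]
Put $\ell_1=z$ and $\ell_2=z^\beta$. Fix a smooth $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[\frac34,\infty)$, and set
\[
\chi_i=\chi\Big(\frac r{s_i\ell_i}\Big),\qquad\Sigma_i=\{\tfrac12s_i\ell_i<r<s_i\ell_i,\ 0<z<\tfrac12\}.
\]

\textbf{Step 1. (The outer problem)} We use the following result \cite[\S1]{LM}: a translation invariant elliptic operator of order $n$ on a vector bundle over $\R\times S^n$ is an isomorphism $e^{\theta t}H^n\to e^{\theta t}L^2$ for all $\theta$ outside a discrete set. Apply it, with $t=\log|X|$, to $|X|^n$ times the Jacobi operator of $u_{U_*}$, and fix such a $\theta\in(0,\beta-1)$. The inverse commutes with the symmetries in (F3) and with the reflection in \eqref{eq:Ustar}.

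For $\ep>0$, let $\mathcal K$ be the set of pairs of angles $(f_1,f_2)$ such that $f_i$ vanishes outside $\Sigma_i$ and
\[
\int|X|^{n-1-2\theta}f_1^2\le\ep^2,\qquad\int z^{-5\beta}f_2^2\le1 .
\]
In the weak topology $\mathcal K$ is convex, compact and metrizable. Extend $f_1$ oddly in $z$. If $\ep$ is small, then (F1) on dyadic annuli and the contraction principle give $U_0=U_*+\phi_0$, with $\phi_0$ odd in $z$, such that
\begin{equation}\label{eq:U0}
\cN(U_0)=f_1\ \text{ in }B_1\setminus\{0\},\qquad\sum_{j\le n}\int_{B_1}|X|^{2j-2\theta-n-1}|\na^j(\phi_0\om)|^2\le C\ep^2 .
\end{equation}
As at the end of Section \ref{sec:glue}, uniqueness of the fixed point shows that $U_0$ is weakly continuous on $\mathcal K$. All estimates below are uniform on $\mathcal K$.

\textbf{Step 2. (The radii)} Suppose that $\ell=z^\alpha$, that $\ell^2b\to b_\infty$, and that $\nu>\ell'(0)$ satisfies $\nu^2-\ell'(0)\nu=-Jb_\infty/I$. In terms of $w=\ell\la'/\la-\nu$, the equation $I\la''+Jb\la=0$ reads
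\[
\ell w'+(2\nu-\ell'(0))w=-w^2+(\ell'-\ell'(0))(\nu+w)-\frac JI(\ell^2b-b_\infty).
\]
Use $\int dz/\ell$ as the variable, and integrate the left side from $-\infty$, which corresponds to $z=0$. Since $2\nu-\ell'(0)>0$, the contraction principle gives a unique small solution on some interval $(0,z_*]$. It tends to $0$ as $z\to0$ and depends continuously on $b$. This determines a function $\la$ satisfying (A2), up to a constant factor.

\textbf{Step 3. (Two bubbles)} By \eqref{eq:U0}, $U_0((0,z)+z\,\cdot\,)$ converges to $U_*((0,1)+\cdot\,)$ in $H^n(B_{1/2})$ at the rate $z^\theta$. On $\{r<s_1z/2\}$ we have $\cN(U_0)=0$. By (F2) and interpolation the convergence is smooth near $0$, and $z^2b=-c_0/4+O(z^{\theta/2})$. Step 2 applies with $\nu=\beta$ and gives $w=O(z^{\theta/2})$. We can therefore normalize the resulting function $\la_1$ by
\[
\la_1(z)/z^\beta\to1 .
\]
Then $(U_0,\la_1,f_2)$ is an admissible family of the first type. Let $h_1$ be given by Lemma \ref{lem:glue}, and put $U_1=U_0+\chi_1h_1$ for small $z>0$.

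By \eqref{eq:hbound}, $U_1((0,z)+z^\beta\,\cdot\,)-\pi\to Q(r)-\pi$ in $H^n(B_{1/2})$. For small $z$ we have $\cN(U_1)=0$ on $\{r<s_2z^\beta/2\}$. So the convergence is smooth near $0$, and the coefficient $b$ of $U_1-\pi$ satisfies $z^{2\beta}b\to-c_0$. Step 2 applies with $\nu=\nu_2$. Normalize the resulting function $\la_2$ by its value at a fixed point $z$. Then
\begin{equation}\label{eq:la2}
\log\la_2(z)=-\Big(\frac{\nu_2}{\beta-1}+o(1)\Big)z^{1-\beta}.
\end{equation}
The family $(U_1-\pi,\la_2,0)$ is admissible of the second type. Let $h_2$ be given by Lemma \ref{lem:glue}, and put $U_2=U_1+\chi_2h_2$. In both applications, continuity of $b$, and hence of $\la_i$, in $C^\infty_\loc$ follows from weak continuity and (F2).

\textbf{Step 4. (The fixed point)} For small $z>0$ we have $\Sigma_2\subset\{\chi_1=1\}$, and so
\[
\cN(U_2)=f_1+f_2-g_1-g_2,\qquad g_i:=-1_{\Sigma_i}\big(\cN(U_i)-\cN(U_{i-1})\big).
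\]
On $\Sigma_i$ we have $d\simeq\ell_i$. By (F1) and \eqref{eq:hbound}, the root mean square of $g_i$ on the balls $B_{d/8}(X)$ is at most $C\ell_i^{-n-1}\la_i$. Hence
\begin{align*}
\int_{\{z<z_0\}}|X|^{n-1-2\theta}g_1^2&\le C\int_0^{2z_0}z^{2(\beta-1-\theta)-1}\,dz,\\
\int_{\{z<z_0\}}z^{-5\beta}g_2^2&\le C\int_0^{2z_0}z^{-(n+7)\beta}\la_2^2\,dz .
\end{align*}
By $\theta<\beta-1$ and \eqref{eq:la2}, both right sides tend to zero with $z_0$. For small $z_0$, the map $(f_1,f_2)\mapsto1_{\{z<z_0\}}(g_1,g_2)$ therefore sends $\mathcal K$ into itself. It is weakly continuous by (F1). By the Schauder--Tychonoff theorem it has a fixed point.

For this fixed point, let $\psi=U_2$ for $z>0$, and extend it by $\psi(r,-z)=-\pi-\psi(r,z)$. Then $\psi=U_0$ on $\{r\ge s_1|z|\}$, and $\cN(\psi)=0$ in $B_{z_0}\setminus\{0\}$. By (F2), $u=u_\psi$ is a smooth harmonic or biharmonic map there.

\textbf{Step 5. (Stationarity)} The integral $\int|\na^kv|^2+|\na v|^n$ is finite for $v=u_{U_0}$, by \eqref{eq:U0} and scaling. For $v=u_{\chi_ih_i}$ it is finite as well, since by \eqref{eq:hbound} it is at most
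\[
C\int_0^{2z_0}\int_{\R^n}\frac{\la_i^2\,dx\,dz}{(r^2+\la_i^2)^{(n+2)/2}}\le Cz_0 .
\]
By the addition formulas for sine and cosine, it is finite for $u$. The cutoff functions $\eta_\varrho=\chi(|X|/\varrho)$ satisfy $\int|\na^k\eta_\varrho|^2+|\na\eta_\varrho|^n\le C\varrho$. It follows that $u\in H^k(B_{z_0})$ and that the weak equation holds across the origin.

For the inner variation we have
\[
|\de E_u(\xi)|\le C\int|\na^ku|^2|\na\xi|+(k-1)|\na^2u||\na u||\na^2\xi| .
\]
Since $u$ is a smooth solution away from $0$, we have $\de E_u(\xi)=\de E_u(\eta_\varrho\xi)$. If $\xi(0)=0$, then $|\na(\eta_\varrho\xi)|\le C$ and $|\na^2(\eta_\varrho\xi)|\le C/\varrho$. By H\"older's inequality, $\de E_u(\eta_\varrho\xi)\to0$ as $\varrho\to0$. Thus $\de E_u(\xi)=\mathbf v\cdot\xi(0)$ for all $\xi$, with a fixed vector $\mathbf v$. The map $u(-X)$ is obtained from $u(X)$ by a reflection of the target. Hence $\de E_u(\xi)$ is unchanged when $\xi(X)$ is replaced by $-\xi(-X)$. So $\mathbf v=0$, and $u$ is stationary.

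\textbf{Step 6. (Failure of integrability)} By \eqref{eq:hbound} and (F2),
\[
u\big((0,z)+\la_2(z)\,\cdot\,\big)\to-u_Q\quad\text{in }C^\infty_\loc(\R^{n+1})\text{ as }z\downarrow0 .
\]
The map $u_Q$ is bounded and nonconstant, so $\na^ju_Q\not\equiv0$ for every $j\ge1$. For small $z>0$, integration over the slice at height $z$ gives
\begin{gather*}
\int|\na^ju|^{q/j}\,dx\ge c\,\la_2(z)^{n-q},\\
\int|\na u|^n\log^A(2+|\na u|)\,dx\ge c\,|\log\la_2(z)|^A .
\end{gather*}
By \eqref{eq:la2}, the right sides are not integrable at $z=0$ if $q>n$ and $A=1/(\beta-1)$.

The slice also contains a point with $|x|\le\la_2(z)$ and $|\na u|\ge c/\la_2(z)$. If $\la_2(z)<c'\varrho$, it follows that $r_u(x,z)<\varrho$ for all $|x|<\varrho/2$. By \eqref{eq:la2} this applies for $0<z<c''|\log\varrho|^{-A}$. Hence $\Vol(\{r_u<\varrho\})\ge c\varrho^n|\log\varrho|^{-A}$.

After a dilation, this proves both theorems for $m=n+1$. For larger $m$, let $u$ be independent of the additional variables. Integrating the test fields over those variables shows that $u$ remains weakly harmonic or biharmonic, and stationary.
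\end{proof}

\subsection{Proof of Theorem \ref{thm:set}}

In this subsection $k=2$, $X=(x,z)\in\R^4\times\R^{m-4}$ and $\Sigma=\{0\}\times K$. We now use the bubble of degree one,
\[
\om=x/|x|,\qquad Q=2\arctan(1/\rho).
\]
Thus $u_Q\colon\R^4\to S^4$ is an inverse stereographic projection, and \eqref{eq:N} remains valid. The symbols $L_0$, $Z$ and $\cS^\nu$ refer to this bubble, and $\cS^{\nu+}=\bigcap_{\ep>0}\cS^{\nu+\ep}$.

\begin{lemma}\label{lem:onto}
For $\nu\ge1$, the map $L_0\colon\cS^{\nu+}\to\cS^{(\nu-4)+}$ is onto.
\end{lemma}

\begin{proof}
Now $\mu=3$, and $Q$ corresponds to the solution $v=\sin^{3/2}\vt$ of \eqref{eq:v}. Along it, the formula in \eqref{eq:convex} gives $\pa_vW\ge11v^{-4/3}$. So \eqref{eq:stable} and Lemma \ref{lem:L0}(i) hold with the same proofs. The characteristic roots at infinity are $\pm1$ and $\pm3$. Since $Z\sim-2\rho^{-1}$ and $\De(\rho^{-1}\om)=-4\rho^{-3}\om$, Green's formula gives $\langle L_0\rho,Z\rangle=32|S^3|\ne0$.

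Let $f\in\cS^{(\nu-4)+}$. Solve $L_0\varphi=f$ near infinity by variation of constants, with growth $\rho^{\nu+\ep}$ for every $\ep>0$. Subtract a cutoff of this solution, and then a suitable multiple of $\rho$. This reduces the problem to $f\in\cS^{-4}$ with $\langle f,Z\rangle=0$. The proof of Lemma \ref{lem:L0}(ii) applies to such $f$.
\end{proof}

\begin{lemma}[Solutions up to a smooth error]\label{lem:approx}
There is a map $v\in H^2(B_2,S^4)$ with $\sing(v)=\Sigma$ and the following properties.
\begin{itemize}
\item[(i)] The tangential part $\cT$ of $\De^2v$, and the functions $\cT\cdot\pa_iv$, extend smoothly across $\Sigma$.
\item[(ii)] For all compactly supported $V\in H^2\cap L^\infty$ with $V\perp v$, and all $\xi\in C_c^\infty(B_2,\R^m)$,
\[
\int\De v\cdot\De V=\int\cT\cdot V,\qquad\de E_v(\xi)=\int\cT\cdot\pa_\xi v .
\]
\item[(iii)] The function $\inf_{t\ge|\na v|}\Psi(t)$ is not integrable on any open set that meets $\Sigma$.
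\end{itemize}
\end{lemma}

\begin{proof}
Let $\eta\colon\R^{m-4}\to[0,1]$ be smooth with zero set $K$. For $0\le\ep\le1$ put
\[
\la=\exp\big(-1/(\eta+\ep)\big),\qquad y=x/\la,\qquad d=\la R=(r^2+\la^2)^{1/2}.
\]
On $B_2$, each derivative of $\log\la$ is bounded by a constant times a power of $|\log\la|$. In particular $|\na^id|\le C_id^{1-i}$. All constants in this proof are independent of $\ep$.

\textbf{Step 1. (Formal solution)} We look for a formal solution $Q(\rho)+\sum_{j\ge1}\psi_j$ of $\cN=0$. Each $\psi_j$ is to be a finite sum of terms $\la^{2j}P(z)\varphi(\rho)$, where $P$ is a polynomial in the derivatives of $\log\la$ and $\varphi\in\cS^{(2j-1)+}$. We have
\[
\la^4\De^2=\De_y^2+2\la^2\De_y\De_z+\la^4\De_z^2,
\]
with the $z$-derivatives taken at fixed $x$. Such a derivative acts on functions of $y$ as $-(\pa_z\log\la)\La$, so it preserves the form of these terms. Also, $u_Q$ differs from a constant by a symbol of order $-1$. Expand $\la^4\cN$ by \eqref{eq:N}, and collect the explicit powers of $\la^2$. The equation at order $j$ says that $L_0\psi_j$ is a finite sum of terms $\la^{2j}P(z)f(\rho)$ with $f\in\cS^{(2j-5)+}$, determined by $\psi_1,\dots,\psi_{j-1}$. Lemma \ref{lem:onto} solves these equations in turn. The solutions satisfy
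\[
|\na^i(\psi_j\om)|\le C_{ij}\,\la^{1/2}d^{2j-1-i}.
\]
For $\ep=0$ they therefore extend smoothly by zero across $\{x\ne0,\ z\in K\}$, as does $Q(r/\la)$.

\textbf{Step 2. (Summation)} As in Borel's lemma, choose $t_j\downarrow0$, independent of $\ep$, so that $\psi^\ep=Q+\sum_j\chi(d/t_j)\psi_j$ satisfies
\[
\Big|\na^i\Big(\big(\psi^\ep-Q-\sum_{j\le j_0}\psi_j\big)\om\Big)\Big|\le C_{i,j_0}\,\la^{1/2}d^{2j_0+1-i}\qquad\text{for all }i,j_0\ge0 .
\]
Let $v^\ep=u_{\psi^\ep}$ and $\cT^\ep=\cN(\psi^\ep)\be_{\psi^\ep}$. Then $|\na^iv^\ep|\le C_id^{-i}$. Taylor's formula and the equations up to order $j_0$ give $|\na^i\cT^\ep|\le C_{i,j_0}d^{j_0-3-i}$. Put $v=v^0$. For $\ep=0$ the function $d$ is Lipschitz and vanishes exactly on $\Sigma$. Since $j_0$ is arbitrary, (i) follows.

The map $v$ is smooth off $\Sigma$. It equals the north pole at $(x,z)$ for $x\ne0$, $z\in K$, and the south pole at $(0,z)$ for $z\notin K$. As $K$ has empty interior, $\sing(v)=\Sigma$.

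\textbf{Step 3. (The weak identities)} The bounds above give
\[
|\na^2v^\ep|^2+|\na v^\ep|^4\le C(\la^2d^{-6}+d^{-3}).
\]
The integral of the right side over $\{|x|<2\}$ is bounded independently of $z$ and $\ep$. For $z\notin K$, $v^\ep\to v$ smoothly near the slice at $z$. Since $K$ is a null set, dominated convergence in $z$ gives $v^\ep\to v$ in $H^2\cap W^{1,4}$.

For $\ep>0$ the map $v^\ep$ is smooth. So it satisfies (ii), with $\cT^\ep$ in place of $\cT$ and $V-(V\cdot v^\ep)v^\ep$ in place of $V$. These test functions converge to $V$ weakly in $H^2$. The inner variation is continuous under strong $H^2$ convergence. Letting $\ep\to0$ proves (ii).

\textbf{Step 4. (Choice of $\eta$)} Let $W_i$ be the Whitney cubes of $\R^{m-4}\setminus K$. Take $\eta$ to be a combination of a Whitney partition of unity with small positive coefficients. We can make them so small that, for $\ep=0$,
\[
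|W_i|\,\la^4\inf_{t\ge1/\la}\Psi(t)\ge1\quad\text{on }W_i .
\]
For $z\notin K$ close to $K$, Step 2 gives $|\na v|\ge1/\la$ on $\{r<\la\}$. So each $W_i$ close to $K$ contributes at least a fixed positive amount to the integral in (iii). Every neighborhood of a point of $K$ contains infinitely many $W_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:set}]
Let $v$ and $\cT$ be as in Lemma \ref{lem:approx}. We first construct a smooth map $G\colon B_{3/2}\to\R^{m+2}$ with
\begin{equation}\label{eq:G}
\De^2G\cdot\pa_iG=-\cT\cdot\pa_iv,\qquad|\De^2G|\ge1 .
\end{equation}
Put $F=(-\cT\cdot\pa_iv)_{i=1}^m$ and $G=(MX+M^{-1}w(X),\cos X_1,\sin X_1)$, where $M$ is a large constant. Then \eqref{eq:G} holds if
\[
\De^2w=\big(\mathrm{Id}+M^{-2}(Dw)^T\big)^{-1}F .
\]
For large $M$, the contraction principle in $C^{4,1/2}$ solves this system on $B_{3/2}$ with zero Dirichlet data. The solution is smooth, and it is bounded in $C^{4,1/2}$ independently of $M$. So $X\mapsto MX+M^{-1}w$ is a diffeomorphism onto its image. Hence $G$ has a smooth left inverse $\varpi$, defined on a neighborhood of $G(\overline{B_1})$.

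Let $u=(v,G)$. For $P\in S^4$ and $P'$ in this neighborhood, put
\[
\Theta(P,P')=\cT(\varpi P')\cdot P+(\De^2G)(\varpi P')\cdot\big(P'-G(\varpi P')\big).
\]
Off $\Sigma$ we have $\cT\cdot v=0$, and so $\pa_i\cT\cdot v=\De^2G\cdot\pa_iG$ by \eqref{eq:G}. Thus the terms of $d\Theta$ that contain $d\varpi$ cancel along $u$, and
\begin{equation}\label{eq:Theta}
\Theta(u)=0,\qquad\na\Theta(u)=(\cT,\De^2G).
\end{equation}
Let $\mathcal R$ be the closure of $u(\overline{B_1}\setminus\Sigma)$. It is compact and connected, and on it $\Theta=0$ and $|\na\Theta|\ge1$.

Keeping $\Theta$ unchanged near $\mathcal R$, extend it to a smooth function on $S^4\times\R^{m+2}$ that equals $1$ outside a compact set. Let $\Xi$ be a smooth function with values in $[0,1]$ whose zero set is a compact neighborhood of $\mathcal R$ on which $\na\Theta\ne0$. By Sard's theorem, applied to $\Theta/\Xi$, zero is a regular value of $\Theta-t\Xi$ for some $t\in(0,1)$. Let $N$ be the component of $\{\Theta=t\Xi\}$ that contains $\mathcal R$. It is a closed smooth submanifold of $\R^{m+7}$, and $u\in H^2(B_1,N)$.

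For a test function $\xi$, the field $(V,V')=D\pi_N(u)\xi$ lies in $H^2\cap L^\infty$ and is tangent to $N$ along $u$. By Lemma \ref{lem:approx}(ii) and \eqref{eq:Theta},
\[
\frac d{dt}\Big|_{t=0}E(\pi_N(u+t\xi))=\int\cT\cdot V+\De^2G\cdot V'=0 .
\]
For a vector field $\xi$, Lemma \ref{lem:approx}(ii) and \eqref{eq:G} give
\[
\de E_u(\xi)=\int\cT\cdot\pa_\xi v+\De^2G\cdot\pa_\xi G=0 .
\]
So $u$ is stationary biharmonic. Finally, $\sing(u)=\sing(v)=\Sigma$ and $|\na u|\ge|\na v|$, and Lemma \ref{lem:approx}(iii) gives the last assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BV} J.B. van den Berg and R.C. Vandervorst, \emph{Second order Lagrangian twist systems: simple closed characteristics}, Trans. Amer. Math. Soc. 354 (2002), 1393--1420.

\bibitem{Bethuel} F. Bethuel, \emph{On the singular set of stationary harmonic maps}, Manuscripta Math. 78 (1993), 417--443.

\bibitem{BL} C. Breiner and T. Lamm, \emph{Quantitative stratification and higher regularity for biharmonic maps}, Manuscripta Math. 148 (2015), 379--398.

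\bibitem{CWY} S.-Y.A. Chang, L. Wang and P.C. Yang, \emph{A regularity theory of biharmonic maps}, Comm. Pure Appl. Math. 52 (1999), 1113--1137.

\bibitem{CN} J. Cheeger and A. Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. 66 (2013), 965--990.

\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. 219 (2020), 345--466.

\bibitem{Evans} L.C. Evans, \emph{Partial regularity for stationary harmonic maps into spheres}, Arch. Rational Mech. Anal. 116 (1991), 101--113.

\bibitem{GJXZ} C.-Y. Guo, G.-C. Jiang, C.-L. Xiang and G.-F. Zheng, \emph{Optimal higher regularity for biharmonic maps via quantitative stratification}, arXiv preprint, January 2024.

\bibitem{HLP} R. Hardt, F.-H. Lin and C.-C. Poon, \emph{Axially symmetric harmonic maps minimizing a relaxed energy}, Comm. Pure Appl. Math. 45 (1992), 417--459.

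\bibitem{J} J. Jendrej, \emph{Construction of two-bubble solutions for energy-critical wave equations}, Amer. J. Math. 141 (2019), 55--118.

\bibitem{JK} J. Jendrej and J. Krieger, \emph{Concentric bubbles concentrating in finite time for the energy critical wave maps equation}, arXiv:2501.08396.

\bibitem{JLY} W. Jiang, C. Li and W. Yu, \emph{Prescribed singular sets for stationary harmonic maps}, arXiv:2609.21443.

\bibitem{KP} J. Krieger and J.M. Palacios, \emph{Long finite time bubble trees for two co-rotational wave maps}, arXiv:2602.22825.

\bibitem{Li} X. Li, \emph{Hessian estimates for stationary harmonic maps}, arXiv:2612.13666.

\bibitem{Lin} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. 149 (1999), 785--829.

\bibitem{LM} R.B. Lockhart and R.C. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 12 (1985), 409--447.

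\bibitem{NV} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017), 131--227.

\bibitem{PT} L.A. Peletier and W.C. Troy, \emph{Spatial Patterns: Higher Order Models in Physics and Mechanics}, Birkh\"auser, Boston, 2001.

\bibitem{Scheven} C. Scheven, \emph{Dimension reduction for the singular set of biharmonic maps}, Adv. Calc. Var. 1 (2008), 53--91.

\bibitem{Struwe} M. Struwe, \emph{Partial regularity for biharmonic maps, revisited}, Calc. Var. Partial Differential Equations 33 (2008), 249--262.

\bibitem{Wang} C.Y. Wang, \emph{Stationary biharmonic maps from $\R^m$ into a Riemannian manifold}, Comm. Pure Appl. Math. 57 (2004), 419--444.

\end{thebibliography}

\end{document}
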